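# Endpoint derivative estimates for weak solutions of the Navier–Stokes equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that second derivatives of weak solutions of the three-dimensional Navier–Stokes equations in the energy class belong to $L^{4/3}_{\rm loc}$ in space-time. This is the endpoint left open by Constantin, Lions and Vasseur–Yang. In a smooth bounded domain with the no-slip condition, the estimate holds up to the boundary, the pressure Hessian is integrable, and the wall shear stress is in $L^{3/2}$. For suitable weak solutions we obtain the interior endpoint $\nabla^nu\in L^{4/(n+1)}_{\rm loc}$ for every $n$.

## 1. Introduction

Let $\Omega$ be $\mathbb R^3$, $\mathbb T^3$, or a bounded domain in $\mathbb R^3$ with $C^\infty$ boundary. For $0<T<\infty$, consider
$$\partial_tu+u\cdot\nabla u+\nabla p=\Delta u,\qquad \operatorname{div}u=0,\qquad u|_{\partial\Omega}=0,\qquad u(0)=u_0.\tag{1.1}$$
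A *weak solution* is a divergence-free field $u\in C_w([0,T];L^2)\cap L^2(0,T;H^1_0)$ that satisfies (1.1) against divergence-free test fields. No energy inequality is assumed. It is *suitable* if $p\in L^{3/2}_{\rm loc}$ and the local energy inequality of [CKN] holds in the interior. Put
$$D=\int_0^T\!\!\int_\Omega|\nabla u|^2 .$$
For Leray–Hopf solutions, $D\le\frac12\|u_0\|_2^2$.

The integral $\iint|\nabla^nu|^{4/(n+1)}$ has the same scaling as $D$. Whether it is locally finite has been open for every $n\ge2$.

### Previous results

**Interior estimates.** Constantin [Co] constructed periodic solutions with $\nabla^2u\in L^{4/3-\varepsilon}$. Lions [Li] reached the weak space $L^{4/3,\infty}$. Vasseur [Va] and Choi–Vasseur [CV] treated higher derivatives of smooth solutions, reaching $L^{4/(n+1),\infty}_{\rm loc}$.

The best result is due to Vasseur and Yang [VY1]. For suitable solutions in $\mathbb R^3$, they showed that $\nabla^2u$ is in the Lorentz space $L^{4/3,s}_{\rm loc}$ for every $s>4/3$. They proved analogous bounds for higher vorticity derivatives of smooth solutions, and noted that their method misses the endpoint. Yang [Ya] obtained weak-type trace and mixed-norm estimates. See [WWWZ] for a recent account.

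**Estimates up to the boundary.** To our knowledge, the best space-time exponent for $\nabla^2u$ up to a no-slip boundary is the classical $5/4$ given by linear Stokes theory [SW, GS].

Vasseur and Yang [VY2] derived an $L^{3/2}$ bound for the boundary vorticity formally, pointing out that the required integrability of $\nabla^2\operatorname{curl}u$ was unknown. In [VY2, VY3] they proved a weak $L^{3/2}$ bound for a local average of the boundary vorticity.

### New results

When $\Omega$ is bounded, fix $0<t_0<\min(1,T)$ and set
$$d(x)=\operatorname{dist}(x,\partial\Omega),\qquad \mathcal E=D+t_0^{-1/2}\|u_0\|_2+Tt_0^{-2}.$$

**Theorem 1.** *Let $\Omega$ be a smooth bounded domain. Every weak solution satisfies*
$$\int_{t_0}^T\!\!\int_\Omega\Big(|\nabla^2u|^{4/3}+|\nabla^2p|\Big)+\int_{t_0}^T\!\!\int_{\partial\Omega}|\nabla u|^{3/2}\le C(\Omega)\,\mathcal E .$$

**Theorem 2.** *(a) Let $\Omega=\mathbb R^3$ or $\mathbb T^3$. There are constants $C_n$, depending only on $n$, such that*
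$$\iint_{\{|\nabla^nu|>C_nt^{-(n+1)/2}\}}|\nabla^nu|^{\frac4{n+1}}\,dx\,dt\le C_nD .$$
*This holds for every weak solution if $n=2$, and for every suitable weak solution if $n\ge3$.*

*(b) Let $\Omega$ be a smooth bounded domain, $u$ suitable, and $n\ge3$. Then, with $C=C(n,\Omega)$,*
$$\iint_{\{t>t_0,\ |\nabla^nu|>Cd^{-n-1}\}}|\nabla^nu|^{\frac4{n+1}}\,dx\,dt\le C\mathcal E .$$

By [CKN], a suitable solution is smooth in $x\in\Omega$ for almost every $t$, so these derivatives are well defined. The case $n=3$ gives $\nabla^3u\in L^1_{\rm loc}$.

For a solution $u^\nu$ with viscosity $\nu\le1$, apply Theorem 1 to $\nu^{-1}u^\nu(t/\nu,x)$. This gives
$$\nu^{5/3}\!\int_{t_0}^T\!\!\int_\Omega|\nabla^2u^\nu|^{4/3}+\int_{t_0}^T\!\!\int_{\partial\Omega}|\nu\nabla u^\nu|^{3/2}\le C(\Omega)\Big(\nu\!\int_0^T\!\!\int_\Omega|\nabla u^\nu|^2+\sqrt{\tfrac{\nu}{t_0}}\,\|u^\nu_0\|_2+\frac{\nu T}{t_0^2}\Big).$$
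Thus the formal estimate of [VY2] holds at positive times, without averaging, up to errors that vanish as $\nu\to0$.

### Method

We use the scheme of [VY3]: stop at the scale where the rescaled dissipation reaches a small constant, apply a linear estimate at that scale, and count the stopping scales. The stopping rule in [VY3] uses space-time averages. The count then goes through the maximal function of an $L^1$ function and is only of weak type.

We stop along a single particle path, using only integrals in time. The scale-invariant quantity $r^2\int_{t-r^2}^tF\,ds$ grows geometrically with $r$, which makes the count of strong type (Section 3). The matching linear estimate comes from centering the heat kernel on the particle (Sections 5 and 6). At the wall we also need a new $L^1$ estimate for the pressure (Section 4).

Several tools are borrowed. Rescaling along trajectories comes from [Va, CV], and integrating maximal functions along the flow comes from Crippa–De Lellis [CD]. The Stokes pressure is used as in Liu–Liu–Pego [LLP]. The counting argument is related to the dyadic estimates for $BV$ in [CDDD].

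## 2. Notation and standard facts

Constants may depend on $\Omega$, but not on $u$, $T$ or $t_0$. If $\Omega$ is bounded, we extend $u$ by zero, so that it is divergence-free on $\mathbb R^3$. Functions on $\mathbb T^3$ are regarded as periodic functions on $\mathbb R^3$, with norms taken over one period.

We write $\langle g\rangle_{x,r}$ for the average of $g$ over $B(x,r)$, and $Mg(x)=\sup_r\langle|g|\rangle_{x,r}$. Throughout,
$$q=\tfrac54,\qquad f=u\cdot\nabla u\in L^q((0,T)\times\Omega).$$
By uniqueness and maximal regularity for the linear Stokes problem [SW, GS], $u$ satisfies Duhamel's formula. Moreover, $\partial_tu$, $\nabla^2u$ and $\nabla p$ are in $L^q((\tau,T)\times\Omega)$ for every $\tau>0$, locally in space if $\Omega=\mathbb R^3$.

**Pressure.** Let $p_0=(-\Delta)^{-1}\partial_i\partial_j(u_iu_j)$, computed on $\mathbb R^3$ or $\mathbb T^3$. Write $p=p_0+h$ in $\Omega$. Then $h$ is harmonic, and $h=0$ when there is no boundary.

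Let $\mathcal Mg=\sup_{\varphi,r}|\varphi_r*g|$ be the grand maximal function. Here $\varphi_r=r^{-3}\varphi(\cdot/r)$, and $\varphi$ ranges over the unit ball of a fixed Schwartz norm of sufficiently high order. The div–curl estimate [CLMS] and Hardy space theory ([FeS], and [Go] in the periodic case) give, for almost every time,
$$\|\nabla^2p_0\|_1+\|\mathcal M\nabla^2p_0\|_1\le C\|\nabla u\|_2^2.\tag{2.1}$$

**Velocity increments.** Put $N=(M|\nabla u|^{12/7})^{7/12}$, so that $\|N\|_2\le C\|\nabla u\|_2$. The Sobolev–Poincaré inequality for $W^{1,12/7}\subset L^4$ and a telescoping sum give, at each Lebesgue point $x$ of $u(t)$,
$$\langle|u-u(x)|^4\rangle_{x,r}^{1/4}\le CrN(x),\qquad \langle|\nabla u|^{4/3}\rangle_{x,r}^{3/4}\le N(x)\qquad(r>0).\tag{2.2}$$
If $\Omega$ is bounded and $x\in\Omega$, then $u$ vanishes on a fixed fraction of $B(x,2r)$ whenever $r\ge d(x)$. Hence
$$|u(x)|+\langle|u|^4\rangle_{x,r}^{1/4}\le CrN(x)\qquad(r\ge d(x)).\tag{2.3}$$

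**Flow.** By DiPerna–Lions [DL], there is a measurable map $X(t,a)$ such that each $X(t,\cdot)$ preserves Lebesgue measure. For almost every $a$, the path $X(\cdot,a)$ is an absolutely continuous solution of $\dot X=u(t,X)$ with $X(0,a)=a$. By Fubini's theorem, a statement valid for almost every $(t,x)$ is valid at almost every time along almost every path.

## 3. A counting lemma

For $0\le g\in L^1(\mathbb R)$ and $r,z>0$, define
$$J_rg(t)=\int_{t-r^2}^t\frac{g(s)}{\sqrt{t-s}}\,ds,\qquad K_rg(t,z)=\int_{t-r^2}^t\frac{g(s)}{t-s+z^2}\,ds .$$

**Lemma 3.** *With both sums taken over $r\in2^{\mathbb Z}$,*
$$\sum_rr^{-4}\big|\{t:J_rg>r^{-3}\}\big|+\sum_rr^{-4}\big|\{(t,z):K_rg>r^{-3}\}\big|\le C\|g\|_1 .$$

*Proof.* Consider the intervals $I=[jr^2,(j+1)r^2)$ with $j\in\mathbb Z$ and $r=r_I\in2^{\mathbb Z}$. For $\alpha\in\{1,2\}$, put
$$g(I)=\int_Ig,\qquad\theta_I=r_I^\alpha g(I),\qquad\Phi(\theta)=\min(\theta^{1/2},\theta^{4/3}).$$
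Passing from $I$ to its parent at least doubles $\theta_I$. Therefore
$$\sum_Ir_I^{-\alpha}\Phi(\theta_I)=\int g(s)\sum_{I\ni s}\min(\theta_I^{-1/2},\theta_I^{1/3})\,ds\le C\|g\|_1.\tag{3.1}$$
Let $I^-$ be the left neighbor of $I$, and put $m=g(I)+g(I^-)$. Since $\Phi(\theta+\theta')\le C\Phi(\theta)+C\Phi(\theta')$, the bound (3.1) also holds with $r_I^\alpha m$ in place of $\theta_I$.

Fix $I$ and write $r=r_I$. Minkowski's inequality gives
$$\int_I(J_rg)^{4/3}\le m^{4/3}\int_0^{r^2}\tau^{-2/3}\,d\tau=3m^{4/3}r^{2/3}.$$
By Chebyshev's inequality and the trivial bound by $|I|$,
$$|\{t\in I:J_rg>r^{-3}\}|\le Cr^2\min\big(1,(r^2m)^{4/3}\big)\le Cr^2\Phi(r^2m).$$
Now (3.1) with $\alpha=2$ bounds the first sum.

Similarly,
$$\int_I\int_0^\infty(K_rg)^{4/3}\le m^{4/3}\int_0^{r^2}\!\!\int_0^\infty(\tau+z^2)^{-4/3}\,dz\,d\tau=Cm^{4/3}r^{1/3}.$$
So the set $\{t\in I,\ K_rg>r^{-3}\}$ has measure at most $Cr^3(rm)^{4/3}$. Since $K_rg\le m/z^2$, it also lies in $\{z<r(rm)^{1/2}\}$. Its measure is therefore at most $Cr^3\Phi(rm)$. Apply (3.1) with $\alpha=1$. ∎

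## 4. The pressure up to the boundary

In this section $\Omega$ is bounded.

**Proposition 4.** $\displaystyle\int_{t_0/2}^T\|\nabla h\|_{W^{1,1}(\Omega)}\,dt\le C\big(D+t_0^{-1/2}\|u_0\|_2\big)$.

Let $\mathbb P$ be the Helmholtz projection of $\Omega$, $\mathbb Q=I-\mathbb P$, and $A=-\mathbb P\Delta$ the Stokes operator in $L^q$. The operator $\mathbb Q$ is symmetric and is bounded on $L^m$ and $W^{1,m}$ for $1<m<\infty$.

We use the resolvent theorem [FaS]. Let $\Sigma=\{|\arg\lambda|\le3\pi/4\}\cup\{0\}$. For $\lambda\in\Sigma$ and $b\in L^q$, the problem
$$\lambda v-\Delta v+\nabla P=b,\qquad\operatorname{div}v=0,\qquad v|_{\partial\Omega}=0\tag{4.1}$$
has a unique solution $(v,\nabla P)\in W^{2,q}\times L^q$, and
$$|\lambda|\|v\|_q+\|v\|_{W^{2,q}}+\|\nabla P\|_q\le C\|b\|_q.\tag{4.2}$$
Stationary regularity [Ca] gives $\|v\|_{W^{3,q}}\le C\|Av\|_{W^{1,q}}$, and shows that the solution is smooth on $\overline\Omega$ if $b$ is. These estimates and interpolation imply
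$$\|e^{-tA}\mathbb Pb\|_{W^{k,q}}\le Ct^{-k/2}\|b\|_q\qquad(t>0,\ 0\le k\le3).\tag{4.3}$$

For $v$ in the domain of $A$, let $Sv=\mathbb Q\Delta v$. Let $\mathbb Q_0=\nabla\Delta^{-1}\operatorname{div}$ on $\mathbb R^3$. Both $Sv$ and $(\mathbb Q-\mathbb Q_0)b$ are divergence-free gradients in $\Omega$, so they are harmonic there. Since $\nabla p=\mathbb Q(\Delta u-f)$ and $\nabla p_0=-\mathbb Q_0f$,
$$\nabla h=Su-(\mathbb Q-\mathbb Q_0)f.\tag{4.4}$$

**Lemma 5.** *Let $y\in\Omega$ and $\delta=d(y)$. If $b\in L^q$ is supported in $B(y,\delta/8)$, then*
$$\|(\mathbb Q-\mathbb Q_0)b\|_{W^{1,1}(\Omega)}+\int_0^\infty\|Se^{-tA}\mathbb Pb\|_{W^{1,1}(\Omega)}\,dt\le C\delta^{-2/5}\|b\|_q .$$

*Proof.* By density and Fatou's lemma, assume that $b\in C_c^\infty(B(y,\delta/8))$ and $\|b\|_q=1$. Put $\rho(x)=\delta+|x-y|$. Both $\delta$ and $\rho$ are bounded in terms of $\Omega$.

*Step 1: a weighted resolvent estimate.* Let $(v,P)$ solve (4.1). We claim that, uniformly for $\lambda\in\Sigma$,
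$$\|\rho\nabla Sv\|_{L^q(\Omega)}+\|\rho\nabla(\mathbb Q-\mathbb Q_0)b\|_{L^q(\Omega)}\le C.\tag{4.5}$$

Extend the outer normal to a field $\mathbf n\in C^\infty(\overline\Omega)$ with $|\mathbf n|=1$ on a collar $\{d<d_0\}$. Let $w=|x-y|\chi(|x-y|/\delta)$, where $\chi$ is smooth, vanishes on $[0,1/8]$, and equals $1$ on $[1/4,\infty)$. For $j=1,2,3$, the field $Z=w\,\mathbf n\times e_j$ is tangent to $\partial\Omega$, vanishes near $\operatorname{supp}b$, and satisfies $|\nabla^kZ|\le C_k\rho^{1-k}$.

Define
$$V=\mathcal Lv:=Z\cdot\nabla v-v\cdot\nabla Z+(\operatorname{div}Z)v=\operatorname{curl}(v\times Z).$$
Then $\operatorname{div}V=0$ and $V|_{\partial\Omega}=0$. Apply the first-order operator $\mathcal L$ to (4.1). Since $\mathcal Lb=0$, we obtain
$$\big|\lambda V-\Delta V+\nabla(Z\cdot\nabla P)\big|\le C\big(|\nabla P|+|\nabla^2v|+\rho^{-1}|\nabla v|+\rho^{-2}|v|\big).$$
Because $2q<3$, Hardy's inequality, applied to an extension of $v$ to $\mathbb R^3$, bounds the $L^q$ norm of the last two terms by $C\|v\|_{W^{2,q}}$. Using (4.2) first for $v$ and then for $V$, we find $\|\nabla(Z\cdot\nabla P)\|_q\le C$. Hence $\|(\nabla^2P)Z\|_q\le C$.

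Let $\Omega'=\{x\in\Omega:d<d_0,\ |x-y|>\delta/4\}$. On this set, $w\ge\rho/5$ and $\Delta P=0$. Every symmetric trace-free matrix $\Lambda$ satisfies $|\Lambda|\le C\sum_j|\Lambda(\mathbf n\times e_j)|$ when $|\mathbf n|=1$. Therefore
$$\|\rho\nabla^2P\|_{L^q(\Omega')}\le C.$$

Now $\nabla P=\mathbb Qb+Sv$. As $\lambda\to+\infty$, $Av=A(\lambda+A)^{-1}\mathbb Pb\to0$ in $L^q$, and so $Sv\to0$ in $L^q$. Lower semicontinuity gives $\|\rho\nabla\mathbb Qb\|_{L^q(\Omega')}\le C$. Subtracting, we get $\|\rho\nabla Sv\|_{L^q(\Omega')}\le C$ for all $\lambda\in\Sigma$. On $\Omega'$ we also have
$$\rho|\nabla\mathbb Q_0b|\le C\rho^{-3}\|b\|_1\le C\delta^{3/5}\rho^{-3},$$
and the last function has $L^q$ norm at most $C$.

On $\Omega\setminus\Omega'$ we have $\rho\le Cd$. There we use the interior estimate $\|d\nabla g\|_q\le C\|g\|_q$ for harmonic $g$. This proves (4.5).

Since $\|\rho^{-1}\|_5\le C\delta^{-2/5}$, Hölder's inequality gives $\|\nabla(\mathbb Q-\mathbb Q_0)b\|_1\le C\delta^{-2/5}$. Also $\|(\mathbb Q-\mathbb Q_0)b\|_{L^1(\Omega)}\le C$. This bounds the first term of the lemma.

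*Step 2: times $t\ge\delta^2$.* From now on, let $v(t)=e^{-tA}\mathbb Pb$ and $g(t)=Sv(t)$. The formula
$$e^{-tA}=\frac1{2\pi i}\int_{\partial\Sigma}e^{\lambda t}(\lambda+A)^{-1}\,d\lambda$$
and (4.5) give
$$\|\rho\nabla g(t)\|_q\le C/t.\tag{4.6}$$
By (4.3), we also have $\|\nabla g(t)\|_q\le Ct^{-3/2}$. Thus
$$\|\nabla g(t)\|_1\le Ct^{-1}\|(\rho+\sqrt t)^{-1}\|_5\le Ct^{-6/5}.$$
The integral over $t\ge\delta^2$ is at most $C\delta^{-2/5}$.

*Step 3: times $t<\delta^2$.* We use the trace inequality
$$\|\varphi\|_{L^m(\partial\Omega)}\le C\|\varphi\|_m^{1-1/m}\|\varphi\|_{W^{1,m}}^{1/m}.$$
Together with (4.3), it gives $\|\nabla v(t)\|_{L^q(\partial\Omega)}\le C\min(t^{-9/10},t^{-3/2})$ for all $t>0$.

Let $\psi\in C_c^\infty(\Omega;\mathbb R^3)$. Since $\Delta v=-\operatorname{curl}\operatorname{curl}v$ and $\operatorname{curl}\mathbb Q\psi=0$,
$$\Big|\int_\Omega g\cdot\psi\Big|=\Big|\int_{\partial\Omega}(\mathbf n\times\operatorname{curl}v)\cdot\mathbb Q\psi\Big|\le C\min(t^{-9/10},t^{-3/2})\|\psi\|_5^{4/5}\|\psi\|_{W^{1,5}}^{1/5}.\tag{4.7}$$
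Take for $\psi$ a coordinate vector times a first derivative of a radial mollifier of radius $d(x)/2$ centered at $x$. Then $\|\psi\|_5\le Cd(x)^{-17/5}$ and $\|\psi\|_{W^{1,5}}\le Cd(x)^{-22/5}$. The mean value property yields
$$|\nabla g(t,x)|\le Ct^{-9/10}d(x)^{-18/5}.\tag{4.8}$$

For $0<\kappa<1$, let $\Omega_\kappa=\{x\in\Omega:d>\kappa\delta,\ \rho<\delta/\kappa\}$. Since $|\{d\le s\}\cap B(y,r)|\le Csr^2$, summation over dyadic annuli gives
$$\int_{\Omega\setminus\Omega_\kappa}\rho^{-5}\le C\kappa\delta^{-2}.$$
Use (4.8) on $\Omega_\kappa$, and (4.6) with Hölder's inequality on its complement:
$$\|\nabla g(t)\|_1\le\frac{C\delta^{-2/5}}t\Big[(t/\delta^2)^{1/10}\kappa^{-33/5}+\kappa^{1/5}\Big].$$
With $\kappa=(t/\delta^2)^{1/68}$, the bracket equals $2(t/\delta^2)^{1/340}$. So the integral over $t<\delta^2$ is at most $C\delta^{-2/5}$.

Finally, fix a scalar $\psi_0\in C_c^\infty(\Omega)$ with integral one. Poincaré's inequality gives $\|g\|_1\le C\|\nabla g\|_1+C|\int g\psi_0|$. By (4.7), the last term has time integral at most $C$. ∎

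*Proof of Proposition 4.* Partition $\Omega$ into Whitney cubes $U$. Choose them so that $U$, with center $y_U$, lies in $B(y_U,d(y_U)/8)$ and has side comparable to $d(y_U)$. The Hölder and Sobolev inequalities give
$$d(y_U)^{-2/5}\|f\|_{L^q(U)}\le C\|u\|_{L^6(U)}\|\nabla u\|_{L^2(U)}\le C\int_U\Big(|\nabla u|^2+\frac{|u|^2}{d^2}\Big).$$
Apply Lemma 5 to each $1_Uf(s)$ and sum. Hardy's inequality $\|u/d\|_2\le C\|\nabla u\|_2$ gives
$$\|(\mathbb Q-\mathbb Q_0)f(s)\|_{W^{1,1}}+\int_0^\infty\|Se^{-tA}\mathbb Pf(s)\|_{W^{1,1}}\,dt\le C\|\nabla u(s)\|_2^2.\tag{4.9}$$
For $\sigma>0$, Duhamel's formula and (4.3) give
$$\|Se^{-\sigma A}u(t)\|_{W^{1,1}}\le Ct^{-3/2}\|u_0\|_2+\int_0^t\|Se^{-(t-s+\sigma)A}\mathbb Pf(s)\|_{W^{1,1}}\,ds .$$
Integrate over $t\in(t_0/2,T)$ and use (4.9). For almost every $t$, $u(t)$ is in the domain of $A$. Hence, as $\sigma\to0$, the harmonic fields $Se^{-\sigma A}u(t)$ converge to $Su(t)$ in $L^q$, and so locally with all derivatives. Fatou's lemma and (4.4) finish the proof. ∎

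## 5. A pointwise commutator estimate

If there is no boundary, set
$$F=N^2+\mathcal M\nabla^2p_0,\qquad G=0,\qquad\mathcal I=(0,T),\qquad\mathcal E=D.$$
If $\Omega$ is bounded, set $\mathcal I=(t_0/2,T)$ and, for $x\in\mathbb R^3$ and $\xi\in\partial\Omega$,
$$F(t,x)=N^2+\mathcal M\nabla^2p_0+1_\Omega(x)\sup_{B(x,d(x)/2)}|\nabla^2h|,\qquad G(t,\xi)=M\big(|\nabla p_0|+1_\Omega|\nabla h|\big)(\xi).$$

**Lemma 6.** $\displaystyle\int_{\mathcal I}\int F\,dx\,dt+\int_{\mathcal I}\int_{\partial\Omega}G\,d\xi\,dt\le C\mathcal E$.

*Proof.* By harmonicity and Fubini's theorem, the last term of $F$ has spatial integral at most $C\|\nabla^2h\|_{L^1(\Omega)}$. The bound for $F$ then follows from (2.1) and Proposition 4.

For $G$ we use the following case of an inequality of Adams [Ad]:
$$\int_{\partial\Omega}Mg\le C\|\nabla g\|_{L^1(\mathbb R^3)}\qquad(g\in L^{3/2}(\mathbb R^3)).\tag{5.1}$$
Here is the proof. By Fatou's lemma, we may assume $g\in C_c^\infty$. Since $M1_{B(z,r)}(\xi)\le C(1+|\xi-z|/r)^{-3}$, we have $\int_{\partial\Omega}M1_{B(z,r)}\le Cr^2$. By Gustin's boxing inequality [Gu], a smooth bounded open set $O$ can be covered by balls whose radii satisfy $\sum r_i^2\le C\mathcal H^2(\partial O)$. Thus $\int_{\partial\Omega}M1_O\le C\mathcal H^2(\partial O)$. The bound $Mg\le\int_0^\infty M1_{\{|g|>\lambda\}}\,d\lambda$ and the coarea formula now give (5.1).

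Apply (5.1) to $\nabla p_0$ and to a $W^{1,1}(\mathbb R^3)$ extension of $\nabla h$. Then use (2.1) and Proposition 4. ∎

Let $e^{\tau\Delta}$ be the heat semigroup of $\Omega$, acting on each component, with Dirichlet conditions if $\Omega$ is bounded.

**Lemma 7.** *For almost every $(s,x)\in\mathcal I\times\Omega$ and all $\tau>0$,*
$$|\nabla^2e^{\tau\Delta}u|(x)\le C\tau^{-1/2}N(x),\tag{5.2}$$
$$\big|u\cdot\nabla(\nabla^2e^{\tau\Delta}u)-\nabla^2e^{\tau\Delta}(f+\nabla p)\big|(x)\le\frac{CF(x)}{\sqrt\tau}+\frac{CG(\xi)}{\tau+d(x)^2}.\tag{5.3}$$
*All functions are evaluated at time $s$. If $\Omega$ is bounded, we require $\tau\le1$, and $\xi$ is any boundary point with $|x-\xi|\le3d(x)$. Otherwise the last term is absent.*

*Proof.* Fix $x$. Say that a kernel $k(y)$ has *scale $\ell$ and order $m$* if $|k(y)|\le C\ell^{-3-m}(1+|x-y|/\ell)^{-6}$. For such a kernel,
$$\int|k||g|\,dy\le C\ell^{-m}\sum_{j\ge0}8^{-j}\langle|g|\rangle_{x,2^j\ell}.\tag{5.4}$$

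*The Gaussian part.* Let $\Gamma_\tau$ be the heat kernel of $\mathbb R^3$. Then $\nabla^m\Gamma_\tau(x-y)$ has scale $\sqrt\tau$ and order $m$. By (2.2) and (5.4),
$$|\nabla^2\Gamma_\tau*u|(x)=|\nabla\Gamma_\tau*\nabla u|(x)\le C\tau^{-1/2}N(x).$$
Using also Hölder's inequality,
$$\big|u\cdot\nabla(\nabla^2\Gamma_\tau*u)-\nabla^2\Gamma_\tau*f\big|(x)=\Big|\int\nabla^2\Gamma_\tau(x-y)\,(u(x)-u(y))\cdot\nabla u(y)\,dy\Big|\le\frac{CN(x)^2}{\sqrt\tau}.$$
Finally,
$$|\nabla^2\Gamma_\tau*\nabla p_0|=|\nabla\Gamma_\tau*\nabla^2p_0|\le C\tau^{-1/2}\mathcal M\nabla^2p_0.$$
This proves the lemma when there is no boundary.

*The boundary correction.* Let $H(\tau,x,y)$ be the Dirichlet heat kernel, extended by zero for $y\notin\Omega$. Put $R(\tau,x,y)=\Gamma_\tau(x-y)-H(\tau,x,y)$. For $\tau\le1$ and $m\le3$,
$$|\nabla_x^mR|\le C\tau^{-(3+m)/2}\exp\Big(-c\,\frac{|x-y|^2+d(x)^2}\tau\Big).\tag{5.5}$$
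If $d(x)\le\sqrt\tau$, this follows from $0\le H\le\Gamma$ and the boundary Schauder estimates on parabolic cylinders of size comparable to $\sqrt\tau$. If $d(x)>\sqrt\tau$, use $0\le R\le\Gamma$ and the maximum principle in $(\tau,y)$, which gives
$$R(\tau,x,y)\le\sup_{\tau'\le\tau,\ z\notin\Omega}\Gamma_{\tau'}(x-z).$$
The geometric mean of these two bounds gives (5.5) for $m=0$. Interior estimates in $(\tau,x)$ give the derivatives.

By (5.5), $\nabla_x^mR$ has scale $\ell=\sqrt\tau+d(x)$ and order $m$. Write
$$e^{\tau\Delta}g(x)=\Gamma_\tau*g(x)-\int_{\mathbb R^3}R(\tau,x,y)g(y)\,dy,$$
extending $\nabla p$ to $\mathbb R^3$ as $\nabla p_0+1_\Omega\nabla h$. Since $\ell\ge d(x)$, the estimates (2.2), (2.3) and (5.4) give
$$\int|\nabla_x^2R||u|\le\frac{CN(x)}\ell,\qquad|u(x)|\int|\nabla_x^3R||u|+\int|\nabla_x^2R||f|\le\frac{CN(x)^2}\ell.$$
The first bound completes the proof of (5.2). For $r\ge d(x)$ we have $B(x,r)\subset B(\xi,4r)$, so (5.4) also gives
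$$\int|\nabla_x^2R|\big(|\nabla p_0|+1_\Omega|\nabla h|\big)\le C\ell^{-2}G(\xi).$$

*The harmonic pressure.* It remains to show that
$$|\nabla^2\Gamma_\tau*(1_\Omega\nabla h)|(x)\le C\ell^{-2}G(\xi).$$
If $d(x)\le\sqrt\tau$, this is (5.4). Otherwise, let $\eta$ be a standard cutoff equal to $1$ on $B(0,d(x)/4)$ and supported in $B(0,d(x)/2)$. The kernel $\nabla^2((1-\eta)\Gamma_\tau)(x-y)$ has scale $\ell$ and order $2$, so (5.4) handles it. For the other part, harmonicity gives
$$|(\eta\Gamma_\tau)*\nabla^3h|(x)\le\sup_{B(x,d(x)/2)}|\nabla^3h|\le Cd(x)^{-2}\langle|\nabla h|\rangle_{x,d(x)}\le C\ell^{-2}G(\xi).\qquad∎$$

## 6. Second derivatives

Put $F_a(s)=1_{\mathcal I}(s)F(s,X(s,a))$ and $G_\xi(s)=1_{\mathcal I}(s)G(s,\xi)$. The flow preserves measure, so Lemmas 3 and 6 give, for each $\varepsilon>0$,
$$\sum_{r\in2^{\mathbb Z}}r^{-4}\big|\{(t,a):J_rF_a(t)>\varepsilon r^{-3}\}\big|\le C\mathcal E/\varepsilon,\tag{6.1}$$
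$$\sum_{r\in2^{\mathbb Z}}r^{-4}\big|\{(t,\xi,z):K_rG_\xi(t,z)>r^{-3}\}\big|\le C\mathcal E.\tag{6.2}$$

For $t<T$ and $r\in2^{\mathbb Z}$, call $(t,r)$ *admissible* if:

- $r^2<t$, when there is no boundary;
- $t>t_0$ and $r^2\le t_0/2$, when $\Omega$ is bounded.

Our stopping condition is
$$J_rF_a(t)\le\varepsilon r^{-3}.\tag{6.3}$$
Since $(t-s)^{-1/2}\ge r^{-1}$ in the integral defining $J_r$, it implies
$$r^2\int_{t-r^2}^tF_a\,ds\le\varepsilon,\qquad\int_{t-r^2}^tN(s,X(s,a))\,ds\le\sqrt\varepsilon.\tag{6.4}$$

**Proposition 8.** *Let $\varepsilon$ be sufficiently small. For almost every $(t,a)$ with $x=X(t,a)\in\Omega$, and every $r$ such that $(t,r)$ is admissible and (6.3) holds,*
$$|\nabla^2u(t,x)|\le C_*\big(r^{-3}+K_rG_\xi(t,d(x))\big).$$
*Here $\xi$ is a boundary point nearest to $x$. The last term is absent if there is no boundary.*

*Proof.* Write $X(s)=X(s,a)$. Suppose first that $\Omega$ is bounded. By (2.3), $|\dot X|\le Cd(x)N(s,X)$ as long as $X(s)\in B(x,d(x)/2)$. For small $\varepsilon$, (6.4) and a continuity argument give
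$$|X(s)-x|<d(x)/2\qquad(t-r^2\le s\le t).\tag{6.5}$$
Hence $d(X(s))\ge d(x)/2$ and $|X(s)-\xi|\le3d(X(s))$. So Lemma 7 applies along this part of the path with one fixed $\xi$.

In all cases, for $0<\sigma<1/2$, put
$$W(s,\cdot)=\nabla^2e^{(t+\sigma-s)\Delta}u(s),\qquad t-r^2\le s\le t.$$
The field $u$ solves the heat equation with source $-(f+\nabla p)\in L^q$. By Duhamel's formula, $W$ is absolutely continuous in $s$ with values in $C_b^1(\overline\Omega)$, and
$$\partial_sW=-\nabla^2e^{(t+\sigma-s)\Delta}(f+\nabla p).$$
The chain rule therefore applies to $W(s,X(s))$. Its derivative is the expression estimated in (5.3), with $\tau=t+\sigma-s$.

By (6.4), we can choose $s_0\in(t-r^2,t-r^2/2)$ such that (5.2) holds at $(s_0,X(s_0))$ and $N(s_0,X(s_0))\le r^{-2}$. Then $|W(s_0,X(s_0))|\le Cr^{-3}$. Integrating from $s_0$ to $t$ gives
$$|\nabla^2e^{\sigma\Delta}u(t)|(x)\le C\big(r^{-3}+J_rF_a(t)+K_rG_\xi(t,d(x))\big),$$
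uniformly in $\sigma$.

As $\sigma\to0$, $\nabla^2e^{\sigma\Delta}u\to\nabla^2u$ in $L^q_{\rm loc}$ in space-time, and hence almost everywhere along a fixed sequence. Passing to this limit and using (6.3) proves the claim. ∎

**Proof of Theorem 1.** For dyadic $r$ with $r^2\le t_0/2$, let
$$E_r=\{(t,x)\in(t_0,T)\times\Omega:|\nabla^2u|>2C_*r^{-3}\}.$$
By Proposition 8, for almost every $(t,a)$ with $(t,x)=(t,X(t,a))\in E_r$, either (6.3) fails or $K_rG_\xi(t,d(x))>r^{-3}$.

In the second case, $(t,x)$ lies in the image of the set in (6.2) under the map $(t,\xi,z)\mapsto(t,\xi-z\mathbf n(\xi))$, restricted to $z\le\operatorname{diam}\Omega$. This map is Lipschitz. Since the flow preserves measure, (6.1) and (6.2) give $\sum_rr^{-4}|E_r|\le C\mathcal E$. Therefore
$$\int_{t_0}^T\!\!\int_\Omega|\nabla^2u|^{4/3}\le CT|\Omega|t_0^{-2}+C\sum_rr^{-4}|E_r|\le C\mathcal E.$$

The bound for $\nabla^2p$ follows from (2.1) and Proposition 4. Finally, apply the trace theorem in $W^{1,1}(\Omega)$ to $|\nabla u|^{3/2}$, and then Young's inequality:
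$$\int_{\partial\Omega}|\nabla u|^{3/2}\le C\int_\Omega\big(|\nabla u|^{3/2}+|\nabla u|^{1/2}|\nabla^2u|\big)\le C\int_\Omega\big(1+|\nabla u|^2+|\nabla^2u|^{4/3}\big).$$
Integration in time finishes the proof. ∎

**Proof of Theorem 2(a) for $n=2$.** At a point where $|\nabla^2u|>8C_*t^{-3/2}$, choose the dyadic $r$ with
$$C_*r^{-3}<|\nabla^2u|\le8C_*r^{-3}.$$
Then $r^2<t$, so by Proposition 8 the condition (6.3) fails at almost every such point. Also $|\nabla^2u|^{4/3}\le Cr^{-4}$. Sum over $r$ using (6.1). ∎

## 7. Higher derivatives

Let $u$ be suitable, and write $B_r=B(0,r)$ and $Q_r=(-r^2,0)\times B_r$. We use three known results.

1. Near almost every point, all spatial derivatives of $u$ are continuous in $(t,x)$ ([CKN] and [ESS, Lemma 2.2]).
2. There is $\varepsilon_*>0$ such that every suitable solution $v$ in $Q_2$ with $\|v\|_{L^3(Q_2)}\le\varepsilon_*$ satisfies $\|v\|_{L^\infty(Q_{1/2})}\le C(1+\|v\|_{L^\infty_tL^1_x(Q_2)})$. No smallness of the pressure is needed. This is [Kw, Theorem 1.4], which builds on work of Wolf.
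3. If a solution satisfies $\|v\|_{L^\infty(Q_{1/2})}+\|\nabla v\|_{L^2(Q_{1/2})}\le L$, then $\|\nabla^nv\|_{L^\infty(Q_{1/4})}\le C(n,L)$. This is Serrin's vorticity bootstrap [Se].

**Proposition 9.** *Let $\varepsilon$ be sufficiently small. For almost every $(t,a)$ with $x=X(t,a)\in\Omega$, the following holds. Suppose that $(t,r)$ is admissible, that (6.3) holds, and that $10r\le d(x)$ if $\Omega$ is bounded. Then*
$$|\nabla^nu(t,x)|\le C_n'r^{-n-1}\qquad\text{for all }n\ge1.$$

*Proof.* The definition of $F$ and the bounds (2.2), (6.4) and (6.5) respect the Navier–Stokes scaling. So we may rescale and translate to $r=3$ and $t=0$. Write $N(s)$ and $F(s)$ for the values along the path $X(s)$. Then $\int_{-9}^0F\le\varepsilon$. If $\Omega$ is bounded, (6.5) gives $d(X(s))\ge15$.

*The moving frame.* Let $\phi\in C_c^\infty(B_1)$ be a radial mollifier. Solve
$$\dot Y=(\phi*u)(s,Y),\qquad Y(0)=x.$$
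By (2.2), $|\dot Y-\dot X|\le CN(s)$ while $|Y-X|\le1$. Hence $|Y-X|\le C\sqrt\varepsilon<1$ on $[-9,0]$. Mollifying (1.1) shows that $\ddot Y\in L^{3/2}(-9,0)$. Following [Va], set
$$v(s,y)=u(s,Y+y)-\dot Y,\qquad P(s,y)=p(s,Y+y)+\ddot Y\cdot y.$$
This pair is a suitable solution in $(-9,0)\times B_4$. Its local energy inequality is obtained from that of $u$ by subtracting the momentum equation multiplied by $\dot Y$. By the choice of $Y$ and by (2.2),
$$\int\phi\,v(s)\,dy=0,\qquad\|v(s)\|_{L^4(B_4)}\le CN(s).\tag{7.1}$$

*The pressure.* Let $P_1=(-\Delta)^{-1}\partial_i\partial_j(1_{B_4}v_iv_j)$ and $P_2=P-P_1$. Then $\|P_1(s)\|_2\le CN(s)^2$, and $P_2$ is harmonic in $B_4$. For $y\in B_3$, the mean value property gives
$$\nabla^2P_2(y)=(\phi*\nabla^2p_0)(Y+y)+\nabla^2h(Y+y)-(\nabla^2\phi*P_1)(y).$$
Here $|Y+y-X|\le4$, and the translates of $\phi$ by such vectors form a bounded set of Schwartz functions. The definition of $F$ therefore gives $|\nabla^2P_2|\le CF(s)$ on $B_3$.

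Testing the equation for $v$ with $\phi$ and using (7.1), we get
$$\nabla P_2(s,0)=\int\phi\nabla P_2=\int\big(v\Delta\phi+(v\cdot\nabla\phi)v+P_1\nabla\phi\big).$$
This is bounded by $C(N+N^2)$. Hence $\tilde P=P-P_2(s,0)$ satisfies $\|\tilde P(s)\|_{L^2(B_3)}\le C(N(s)+F(s))$. We conclude that
$$\|v\|_{L^2_tL^4_x(Q_3)}+\|\tilde P\|_{L^1_tL^2_x(Q_3)}\le C\sqrt\varepsilon.\tag{7.2}$$

*The local energy.* Let $\zeta$ be a cutoff equal to $1$ on $Q_2$ and vanishing near the parabolic boundary of $Q_3$. Put $m=\|\zeta v\|_{L^\infty_tL^2_x}$, which is finite. The local energy inequality with test function $\zeta^2$, together with (7.2), gives
$$m^2+\|\zeta\nabla v\|_{L^2}^2\le C\|v\|_{L^2(Q_3)}^2+Cm\Big(\|v\|_{L^2_tL^4_x(Q_3)}^2+\|\tilde P\|_{L^1_tL^2_x(Q_3)}\Big)\le C\varepsilon+Cm\sqrt\varepsilon.$$
Thus $m+\|\nabla v\|_{L^2(Q_2)}\le C\sqrt\varepsilon$, and
$$\|v\|_{L^3(Q_2)}^3\le m\,\|v\|_{L^2_tL^4_x(Q_2)}^2\le C\varepsilon^{3/2}.$$
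For small $\varepsilon$, results 2 and 3 bound $\nabla^nv$ on $Q_{1/4}$. By result 1, the bound extends to $(0,0)$, where $\nabla^nv=\nabla^nu$. Undoing the scaling proves the claim. ∎

**Proof of Theorem 2 for $n\ge3$.** Where $\nabla^nu\ne0$, choose the dyadic $r$ with
$$C_n'r^{-n-1}<|\nabla^nu|\le2^{n+1}C_n'r^{-n-1}.$$
Then $|\nabla^nu|^{4/(n+1)}\le Cr^{-4}$.

In case (a), take $C_n\ge2^{n+1}C_n'$. On the set of integration we then have $r^2<t$. By Proposition 9, the condition (6.3) fails at almost every such point. Summing over $r$ with (6.1) gives the result.

In case (b), take $C\ge20^{n+1}C_n'$, so that $10r\le d(x)$ on the set of integration. The points with $r^2\le t_0/2$ are handled by Proposition 9 and (6.1) in the same way. The remaining points contribute at most $CT|\Omega|t_0^{-2}$. ∎
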